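# Ergodicity, polynomial mixing and sharp regularity for stochastic scalar conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an isoperimetric inequality that bounds the separation of two level sets of a solution linearly by the entropy dissipation between the two levels. It has three consequences for inviscid scalar conservation laws with additive noise.

- On the torus, in every dimension and for a class of fluxes containing all non-degenerate polynomials, there is a unique invariant measure and solutions driven by the same noise synchronize. The sub-cubic and sub-quadratic growth restrictions of Debussche and Vovelle are not needed.
- Mixing is uniform in the initial datum. The rate is logarithmic for every smooth noise and polynomial for non-degenerate noise.
- Solutions gain the optimal fractional regularity allowed by finite entropy dissipation. A version of this holds on arbitrary smoothly moving hypersurfaces.

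## 1. Introduction

We study
$$du+\operatorname{div}A(u)\,dt=dW,\qquad x\in\mathbb T^d=\mathbb R^d/\mathbb Z^d,\qquad W=\sum_k g_k(x)\beta_k(t),\tag{1}$$
where the $\beta_k$ are independent Brownian motions. We also study its analogue on a hypersurface $\Gamma_t$ moving with velocity $v$,
$$\dot u+u\,\nabla_\Gamma\!\cdot v+\nabla_\Gamma\!\cdot F(t,x,u)=\sigma(t,x)\dot B.\tag{2}$$
Well-posedness is known: see [DV1, DV2] for (1), and Chen and Zhang [CZ] for (2).

In these equations the noise injects energy, and there is no viscosity to remove it. The basic questions are whether shocks bring the system to a unique statistical equilibrium, how fast they do so, and how much regularity the nonlinearity creates.

### 1.1 Previous results

**Long-time behaviour.** For the one-dimensional Burgers equation, E, Khanin, Mazel and Sinai [EKMS] constructed a unique invariant measure. Exponential convergence for suitably non-degenerate noise is proved in [Bo, IKZ]. These works use a variational formula, which is not available for (1) when $d\ge2$ or when the flux is neither convex nor concave.

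In those cases the best result is due to Debussche and Vovelle [DV2]; see [CP] for a degenerate parabolic extension. With $a=A'$, they assume that for some $\theta>0$
$$\sup_{\tau\in\mathbb R,\ |n|=1}\big|\{\xi\in\mathbb R:|\tau+n\cdot a(\xi)|<\varepsilon\}\big|\le C\varepsilon^{\theta}.\tag{3}$$
They prove that an invariant measure exists if $|a'(\xi)|\le C(1+|\xi|)$, and that it is unique if $|a'|\le C$. They obtain no rate.

When $d\ge2$, these hypotheses exclude every polynomial flux. Indeed, $a$ must have degree at most two, so (3) forces $d=2$ and $\operatorname{span}(1,a_1,a_2)=\operatorname{span}(1,\xi,\xi^2)$. Then $(\xi-k)^2/c_k$ has the form $\tau+n\cdot a$ with $|n|=1$, where $c_k\to\infty$ as $k\to\infty$. This contradicts (3).

Rates are known for other models, with Dirichlet boundary conditions [DZZ], noise in the flux [GS], or viscosity and damping [GaL].

**Regularity.** A smooth $a$ is *of type $\ell$* if $\sum_{j=1}^{\ell}|n\cdot\partial_\xi^ja|>0$ everywhere, for all $n\ne0$. For such fluxes, velocity averaging gives any order of differentiability below $1/(2\ell+1)$ (Lions, Perthame and Tadmor [LPT]; see also [TT]).

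Crippa, Otto and Westdickenberg [COW] reached the order $1/(\ell+2)$ for unforced equations with power fluxes of Burgers type. Sharp or improved results in one dimension are in [GP, GeL, DW]. For stochastic averaging lemmas see [DV2, GH], and for variable coefficients see [AGV].

### 1.2 New results on the torus

We assume that $\int g_k=0$ and that $\sum_k\|g_k\|^2_{H^{r_0}}<\infty$ for some $r_0>d/2+2$. Put $G^2=\sum_kg_k^2$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$.

The flux is $C^2$, and $a'$ has polynomial growth. We assume that there are $K,\ell\ge1$ and $r\ge0$ such that for all $n\in\mathbb R^d$:

- **(A1)** $|J|\sup_J|n\cdot a'|\le K\operatorname{osc}_J(n\cdot a)$ for every compact interval $J$.
- **(A2)** $\operatorname{osc}_{[\xi,\xi+\delta]}(n\cdot a)\ge K^{-1}|n|\,\delta^\ell\langle\xi\rangle^{-r}$ for $\xi\in\mathbb R$ and $0<\delta\le1$.

*Every polynomial flux with $1,a_1,\dots,a_d$ linearly independent satisfies (A1) and (A2), with $\ell=r=\deg A-1$.* This follows by rescaling and equivalence of norms on polynomials of degree at most $\ell$. The model case is the multidimensional Burgers flux $(u^2/2,\dots,u^{d+1}/(d+1))$, for which $\ell=d$.

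The mean of $u$ is conserved, and the hypotheses are stable under translation in $\xi$. We therefore work in $L^1_0$, the space of mean-zero functions in $L^1(\mathbb T^d)$. Write $D_hu=u(\cdot+h)-u$, and let $\mathcal W_1$ be the Wasserstein distance associated with the $L^1$ norm.

**Theorem A.** *Let $u,v$ solve (1) with the same noise and with data in $L^1_0$. The following hold with constants independent of the data.*

1. *For $p\ge2$ and $t>0$, $\ \mathbb E\|u(t)\|_p^p\le C_p(1+t^{-p})$.*
2. *For $p\ge1$, $p\neq\ell+2$, $t\ge2$ and $h\in\mathbb R^d$,*
$$\mathbb E\int_t^{t+1}\|D_hu(t')\|_p^p\,dt'\le C_p|h|^{\min(1,\;p/(\ell+2))}.$$
3. *There is $c>0$ such that $\mathbb E\|u(t)-v(t)\|_1\le C(\log t)^{-c}$ for $t\ge2$. Moreover $\|u(t)-v(t)\|_1\to0$ almost surely.*
4. *There is exactly one invariant probability measure $\mu$ on $L^1_0$. It is the marginal law of a stationary solution that is a function of the past increments of $W$. For $t\ge2$, $\ \mathcal W_1(\operatorname{Law}u(t),\mu)\le C(\log t)^{-c}$.*

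*In parts 1 and 2 the constants depend on the noise only through $\sup G$.*

Theorem A needs no non-degeneracy of the noise. A single Brownian motion is allowed.

**Theorem B.** *Suppose in addition that $W=\sum_{n\in\mathbb Z^d\setminus0}\sigma_ne_n\beta_n$, where $(e_n)$ is the real trigonometric basis and $|\sigma_n|\ge c|n|^{-\varkappa}$ for some $c,\varkappa>0$. Then for every $\gamma<\gamma_0:=\frac1{2+2\varkappa(\ell+2)}$,*
$$\sup_{u_0\in L_0^1}\mathcal W_1(\operatorname{Law}u(t),\mu)\le C_\gamma\,t^{-\gamma},\qquad t\ge1.$$

To our knowledge, these are the first mixing rates for (1) outside the one-dimensional convex or concave case.

### 1.3 New local results, and moving hypersurfaces

Write $z=(t,x)$, and let $u$ be a progressively measurable random field on an open set $U\subset\mathbb R^{1+d}$. Put
$$f=\mathbf 1_{u(z)>\xi},\qquad \nu=\delta_{u(z)}(d\xi)\,dz.$$
Let $a(z,\xi)\in C^1$, $b(z,\xi)$ and $g_k(z)$ be deterministic, with $b$ and $G$ locally bounded. Put $\mathbf a=(1,a)$.

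We say that $u$ *solves* (K) if there is a random signed Radon measure $q$ such that, for each $\Psi\in C_c^1(U\times\mathbb R)$, almost surely
$$-\iint f\operatorname{div}_z(\mathbf a\Psi)\,dz\,d\xi=-\int\partial_\xi\Psi\,dq+\int b\Psi\,d\nu+\sum_k\iint g_k\Psi(z,u(z))\,dx\,d\beta_k.\tag{K}$$
Entropy solutions solve (K) with $q=m-\frac12G^2\nu$, where $m\ge0$ is the entropy dissipation measure. Deterministic weak solutions with finite entropy production also solve (K).

**Theorem C.** *Let $u$ solve (K), with $a$ smooth and of type $\ell$, and with $\mathbb E|q|$ locally finite. Set $p=\ell+2$ if $a=a(\xi)$, and $p=\max(\ell+2,2\ell-1)$ in general. Let $u_R$ be the truncation of $u$ to $[-R,R]$. Then for compact $U'\subset U$, all $\delta>0$ and all small $h\in\mathbb R^{1+d}$,*
$$\mathbb E\,\big|\{z\in U':|D_hu_R(z)|>\delta\}\big|\le C\,|h|\,\delta^{-p}.$$
*In particular, $u_R\in W^{\alpha,p}_{\rm loc}(U)$ almost surely, for every $\alpha<1/p$.*

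The order $1/(\ell+2)$ is optimal in this class (Section 7). To our knowledge, for $d\ge2$ the integrability $\ell+2$, and this order for general fluxes, are new even without noise.

**Corollary D.** *In the setting of [CZ], let the motion of $\Gamma_t$, $F$ and $\sigma$ be smooth, and let $F_u$ be of type $\ell$ with respect to tangent vectors $n$. For every $u_0\in L^\infty(\Gamma_0)$, the entropy solution of (2) lies almost surely in $W^{\alpha,p}_{\rm loc}$ of the space-time surface over $(0,T)$. Here $p=\max(\ell+2,2\ell-1)$ and $\alpha<1/p$.*

The exponent is the optimal one, $p=\ell+2$, when $\ell\le3$. The ergodic statements do not transfer to all surfaces: uniqueness can fail on the round sphere (Section 7). We do not claim that the mixing rates are optimal.

### 1.4 Method

The function $f$ is monotone in $\xi$, and (K) controls its derivative along $\mathbf a$. We join points by paths that are monotone in $\xi$ and move forwards or backwards along $\mathbf a(\xi)$, and we average over these paths. The resulting inequality is affine invariant, so it is insensitive to the growth and anisotropy of the flux.

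The use of paths is in the spirit of the trajectorial Poincaré inequalities of Guerand and Mouhot [GM]. Section 5 quantifies the small-noise argument of [EKMS, DV2]. Section 6 uses asymptotic coupling [H, BKS] with a feedback gain tending to zero, an idea related to control with vanishing energy [PZ].

## 2. The isoperimetric inequality

Let $B_\lambda$ denote the open ball of radius $\lambda$ about $0$ in $\mathbb R^{1+d}$.

**Lemma 1.** *Suppose (A1) holds for all subintervals of $I$. Let $\phi=\tau+n\cdot a$, and let $J\subset I$ be an interval. Then*
$$\frac1{|J|}\int_J\phi^2\ge\frac1{16K}\sup_J\phi^2,\qquad \sup_J|\phi|\ge\frac12\Big(\frac{|J|}{|I|}\Big)^{C_K}\sup_I|\phi|.$$

*Proof.* By (A1), $|J|\sup_J|\phi'|\le2K\sup_J|\phi|$. So $|\phi|\ge\frac12\sup_J|\phi|$ at all points of $J$ within distance $|J|/(4K)$ of a maximum point. This gives the first bound.

It also shows that passing to a subinterval of relative length at least $1-1/(4K)$ at most halves the supremum. Iterating gives the second bound. ∎

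Let $L\ge1$ be an integer. Call $\mathbf b\in C^1([0,1];\mathbb R^{1+d})$ *$L$-regular* if $|\mathbf b|+|\mathbf b'|\le L$ and
$$\int_J(e\cdot\mathbf b)^2\ge L^{-1}|J|^L\quad\text{for all unit vectors $e$ and all intervals }J\subset[0,1].$$

**Lemma 2.** *Let $\mathbf b$ be $L$-regular, and let $\rho$ be a smooth probability density supported in $B_2$. For $0<\xi\le1$ there are matrices $M(\xi)$ with positive determinant, $M(1)=\mathrm{Id}$ and $M(0+)=0$, and there is a function $\varphi\in C^1(\mathbb R^{1+d}\times(0,\infty))$ vanishing for $\xi\ge1$, such that*
$$\Lambda(z,\xi):=\frac{\rho(M(\xi)^{-1}z)}{\det M(\xi)}\qquad\text{satisfies}\qquad\partial_\xi\Lambda+\mathbf b(\xi)\cdot\nabla_z\varphi=0,\tag{4}$$
*and*
$$\xi^{-1}|\varphi|+|\partial_\xi\varphi|+|z||\nabla_z\varphi|\le\mathcal K(z):=C|z|^{-d-1/4}\mathbf 1_{|z|\le C}.\tag{5}$$
*The constant $C$ depends only on $d$, $L$ and $\|\rho\|_{C^1}$.*

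*Proof.* Let $N=4L(d+2)$ and $\theta(\xi)=\xi^N(1-\xi)^2$. Set
$$\Sigma(\xi)=\int_0^\xi\theta\,\mathbf b\otimes\mathbf b,\qquad M(\xi)=\Sigma(\xi)\Sigma(1)^{-1},\qquad\mathbf c=\theta\,\Sigma(1)^{-1}\mathbf b.\tag{6}$$
Then $M'\zeta=(\mathbf c\cdot\zeta)\mathbf b$ for every vector $\zeta$.

The density $\Lambda(\cdot,\xi)$ is the image of $\rho$ under $M(\xi)$, so it satisfies the continuity equation $\partial_\xi\Lambda+\operatorname{div}_z(\Lambda M'M^{-1}z)=0$. This is (4) with
$$\varphi=\frac{(\mathbf c\cdot\zeta)\rho(\zeta)}{\det M},\qquad\zeta=M^{-1}z.$$
The factor $(1-\xi)^2$ makes the extension of $\varphi$ by zero to $\xi\ge1$ a $C^1$ function.

Integrating over $[\xi/4,\xi/2]$ for the lower bound, we find $c\,\xi^{N+L}\le\Sigma(\xi)\le C\xi^N$. Hence
$$\|M\|+\|M'\|+|\mathbf c|+\xi|\mathbf c'|\le C\xi^N,\qquad\|M^{-1}\|\le C\xi^{-N-L}.$$
We have $\partial_\xi\zeta=-M^{-1}M'\zeta$ and $\partial_\xi\log\det M=\operatorname{tr}(M^{-1}M')$. On the support of $\varphi$ we have $|\zeta|\le2$ and $|z|\le C\xi^N$. There, the left side of (5) is at most
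$$\frac{C\xi^{N-L}}{\det M}\le C\xi^{N-L-(N+L)(d+1)}=C(\xi^{N})^{-d-1/4}\le C|z|^{-d-1/4}.\qquad∎$$

**Proposition 3 (isoperimetric inequality).** *There are constants $C_0,C,\varepsilon_0>0$, depending only on $d$ and $K$, with the following property. Let $u$ solve (K), let $I$ be a compact interval, and let $z_*\in U$ and $s>0$. Suppose that*
$$H=\Big(\frac1{|I|}\int_I\mathbf a(z_*,\xi)\otimes\mathbf a(z_*,\xi)\,d\xi\Big)^{1/2}$$
*is invertible. Put $Q=z_*+sHB_1$ and $Q^*=z_*+sHB_{C_0}$. Assume that $\overline{Q^*}\subset U$, that $a(z,\cdot)$ satisfies (A1) on subintervals of $I$ for each $z\in Q$, and that*
$$s\,\|H\|\,\|H^{-1}\|\sup_{Q^*\times I}|\nabla_za|\le\varepsilon_0.\tag{7}$$
*Then, with $\mathfrak d=|q|+(G^2+|I||b|)\nu$,*
$$\mathbb E\min\Big\{|Q\cap\{u\le\min I\}|,\ |Q\cap\{u\ge\max I\}|\Big\}\le\frac{Cs}{|I|^2}\,\mathbb E\,\mathfrak d(Q^*\times I).\tag{8}$$

*Proof.* **Step 1: normalization.** Write $I=[\xi_0,\xi_0+2\delta]$, and set
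$$z=z_*+sH\hat z,\qquad \xi=\xi_0+\delta\hat\xi,\qquad u=\xi_0+\delta\hat u,\qquad \hat{\mathbf a}=H^{-1}\mathbf a.$$
By (7), $|\nabla_{\hat z}\hat{\mathbf a}|\le\varepsilon_0$, and we take $\varepsilon_0\le\frac12$.

For a unit vector $e$, the root mean square of $e\cdot\hat{\mathbf a}(y,\cdot)$ on $[0,2]$ equals $1$ at $y=0$. It therefore lies in $[\frac12,\frac32]$ for all $y\in B_1$. By (A1) and Lemma 1, $\hat{\mathbf a}(y,\cdot)$ is $L$-regular on $[0,1]$, with $L=L(K)$.

Fix a smooth probability density $\rho$ supported in $B_1$. For $y\in B_1$, apply Lemma 2 to $\hat{\mathbf a}(y,\cdot)$ and $\rho(y+\cdot)$. This gives $M_y,\Lambda_y,\varphi_y$, with $\Lambda_y(\hat z-y,1)=\rho(\hat z)$. Choose $C_0$ so that $\overline{B_1}+\operatorname{supp}\mathcal K\subset B_{C_0}$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ for $\hat\xi\le\varepsilon$ and to $1$ for $\hat\xi\ge2\varepsilon$, with $\chi'\le2/\varepsilon$. Put
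$$\Phi(\hat z,\hat\xi)=\chi(\hat\xi)\,\varphi_y(\hat z-y,\hat\xi).$$
By (5), uniformly in $\varepsilon$,
$$|\Phi|+|\partial_{\hat\xi}\Phi|+|\hat z-y||\nabla\Phi|\le C\,\mathcal K(\hat z-y).\tag{9}$$

**Step 2: monotonicity.** Since $f=\mathbf 1_{\hat u>\hat\xi}$ and $\Lambda_y\ge0$,
$$\int_0^1f\,\partial_{\hat\xi}\big(\chi\Lambda_y(\hat z-y,\cdot)\big)\,d\hat\xi=(\chi\Lambda_y)\big(\hat z-y,\min(\hat u_+,1)\big)\ge\mathbf 1_{\hat u(\hat z)\ge1}\,\rho(\hat z).$$
Integrate in $\hat z$ and use (4). This gives
$$P:=\int\mathbf 1_{\hat u\ge1}\,\rho\ \le\ \iint f\chi'\Lambda_y(\hat z-y,\hat\xi)-\iint f\,\hat{\mathbf a}(y,\hat\xi)\cdot\nabla\Phi.\tag{10}$$

The first term on the right is at most
$$\int\chi'(\hat\xi)\int\mathbf 1_{\hat u>0}\big(y+M_y(\hat\xi)\zeta\big)\rho(y+\zeta)\,d\zeta\,d\hat\xi=:\mathbf 1_{\hat u(y)>0}+Y_0(y).$$
By (6), the maps $y\mapsto y+M_y(\hat\xi)\zeta$ tend to the identity in Lipschitz norm as $\hat\xi\to0$, uniformly for $|\zeta|\le2$. Approximating $\mathbf 1_{\hat u>0}$ in $L^1$ by continuous functions, we get $Y_0\to0$ in $L^1(B_1)$ as $\varepsilon\to0$. Since $|Y_0|\le1$, the convergence also holds in expectation.

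By (9), the second term on the right of (10) differs from $-\iint f\operatorname{div}(\hat{\mathbf a}\Phi)$ by at most $C\varepsilon_0$. Fix $\varepsilon_0$ so that this error is at most $\frac14$.

In the original variables, $-\iint f\operatorname{div}(\hat{\mathbf a}\Phi)\,d\hat z\,d\hat\xi$ is the left side of (K) for the test function
$$\Psi=\frac{s}{\delta\det(sH)}\,\Phi.$$
Write the right side of (K) as $Y_1+Y_2$, where $Y_2$ is the stochastic integral. If $P\ge\frac12$ and $\hat u(y)\le0$, then (10) gives $Y_0+Y_1+Y_2\ge\frac14$. So for each $y$, almost surely,
$$\mathbf 1_{P\ge1/2}\,\mathbf 1_{\hat u(y)\le0}\le12|Y_0|+12|Y_1|+144\,Y_2^2.\tag{11}$$

**Step 3: the error terms.** Put $z_y=(t_y,x_y)=z_*+sHy$ and
$$\kappa(z)=\frac{\mathcal K((sH)^{-1}z)}{\det(sH)},\qquad\bar\kappa(t)=\int\kappa(t,x)\,dx.$$
Then $\int\kappa\le C$. By (9),
$$|\Psi|+\delta|\partial_\xi\Psi|\le Cs\delta^{-1}\kappa(z-z_y)\mathbf 1_I(\xi).$$
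Fubini's theorem gives
$$\int_Q\mathbb E|Y_1|\,dz_y\le Cs\delta^{-2}\,\mathbb E\,(|q|+\delta|b|\nu)(Q^*\times I).$$

The first row of $H$ is a unit vector, because the first component of $\mathbf a$ is $1$. Since $\mathcal K$ is radial, it follows that $\bar\kappa(t)\le Cs^{-1}|t/s|^{-1/4}\mathbf 1_{|t|\le Cs}$. Hence $\int\bar\kappa^2\le C/s$.

Itô's isometry and the Cauchy–Schwarz inequality in $x$ give
$$\mathbb EY_2^2\le\frac{Cs^2}{\delta^2}\,\mathbb E\int\bar\kappa(t-t_y)\,\kappa(z-z_y)\,G^2\,\mathbf 1_{u\in I}\,dz.$$
Therefore $\int_Q\mathbb EY_2^2\,dz_y\le Cs\delta^{-2}\,\mathbb E\,(G^2\nu)(Q^*\times I)$.

**Step 4: conclusion.** Take expectations in (11), integrate over $z_y\in Q$, and let $\varepsilon\to0$. This bounds $\mathbb E\big[\mathbf 1_{P\ge1/2}\,|Q\cap\{u\le\min I\}|\big]$ by the right side of (8).

The function $-u$ solves (K) with reflected coefficients and a reflected measure. The same argument, applied to $-u$ and $-I$, bounds $\mathbb E\big[\mathbf 1_{P'\ge1/2}\,|Q\cap\{u\ge\max I\}|\big]$, where $P'=\int\mathbf 1_{\hat u\le1}\,\rho$. Since $P+P'\ge1$, (8) follows. ∎

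## 3. Local regularity

**Proof of Theorem C.** Let $|n|=1$ and $J=[\xi,\xi+\delta]$. Put $S=\sum_{j=1}^\ell|n\cdot\partial_\xi^ja(z,\xi)|\,\delta^j$. On compact sets, $S\ge c\delta^\ell$. Taylor's formula and equivalence of norms on polynomials give
$$\operatorname{osc}_J(n\cdot a)\ge cS-C\delta^{\ell+1},\qquad\delta\sup_J|n\cdot\partial_\xi a|\le CS+C\delta^{\ell+1}.$$
So on short intervals (A1) holds and $\operatorname{osc}_J(n\cdot a)\ge c\delta^\ell$, locally uniformly.

We may assume that $U'$ is a small ball and that $\delta$ is small. We may also assume $|h|\le c_0\delta^p$ with $c_0$ small, since the estimate is trivial otherwise.

If $|D_hu_R(z)|>2\delta$, then some interval $I=[j\delta,(j+1)\delta]\subset[-R,R]$ lies between $u(z)$ and $u(z+h)$. Let $S_I$ be the set of $z\in U'$ for which $I$ does so. It suffices to prove
$$\mathbb E|S_I|\le C|h|\,\delta^{-\ell-2}\,\mathbb E\,\mathfrak d(U''\times I)\tag{12}$$
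for a fixed compact neighbourhood $U''$ of $U'$, and then to sum over $j$.

Let $X(t,y)$ be the local flow of $a(\cdot,\cdot,j\delta)$, and use $(t,y)$ as coordinates. These coordinate changes and their inverses are smooth, uniformly in $j$ and $\delta$. Multiplying test functions by the Jacobian shows that (K) keeps its form, with a comparable measure $\mathfrak d$ and with velocity
$$\tilde a=(D_yX)^{-1}\big(a(t,X,\xi)-a(t,X,j\delta)\big).$$
Condition (A1) and the oscillation bound persist. Moreover $\tilde a=0$ at $\xi=j\delta$, and $|\nabla_z\tilde a|\le C\delta$ for $\xi\in I$. If $a=a(\xi)$, then $\nabla_z\tilde a=0$.

By Lemma 1, the matrices $H(z)$ built from $\tilde a$ satisfy $\|H\|\le C$ and $\|H^{-1}\|\le C\delta^{-\ell}$. Take $s=C_1|h|\delta^{-\ell}$ with $C_1$ large. In the variable coefficient case $p\ge2\ell-1$, so $s\delta^{1-\ell}\le C_1c_0$. Thus (7) holds if $c_0$ is small.

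For the same reason, if $|z-z'|\le Cs$ then
$$\big||H(z)e|-|H(z')e|\big|\le Cs\sup|\nabla_z\tilde a|\,|e|\le\tfrac12|H(z)e|.$$
Since $e\mapsto|He|$ is the support function of $HB_1$, this gives
$$\tfrac12H(z)B_1\subset H(z')B_1\subset2H(z)B_1.\tag{13}$$

For each $z_*$, consider the set of $z\in S_I$ such that the images of $z$ and $z+h$ in the new coordinates both lie in $Q(z_*)$. Its measure is at most $C$ times the minimum in (8). Integrate (8) against $dz_*/|Q(z_*)|$, and use the following two consequences of (13).

- Two points $z,z'$ at distance at most $C|h|$ both lie in $Q(z_*)$ whenever $z_*\in z+\frac s4H(z)B_1$, provided $C_1$ is large. These $z_*$ have total weight at least $c$.
- The $z_*$ for which a given point lies in $Q^*(z_*)$ have total weight at most $C$.

This proves (12), and hence the stated estimate. Integrating that estimate in $\delta$ gives $\mathbb E\int_{U'}|D_hu_R|^p\le C|h|\log(1/|h|)$, which implies the Sobolev regularity. ∎

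**Proof of Corollary D.** Work in a chart transported by the motion, with area element $\sqrt g$. Let $a$ be the coordinate vector of $F_u$, and put $b=-\xi\,\nabla_\Gamma\cdot v$.

In the entropy inequality of [CZ, Definition 3.1], take $\varrho=0$ and $\eta=\psi/\sqrt g$, with $\psi\ge0$ compactly supported. We have $\partial_t\sqrt g=\sqrt g\,\nabla_\Gamma\cdot v$. The geometry-compatibility assumption of [CZ] gives $\operatorname{div}_x(\sqrt g\,a)=0$. So for convex $\phi$ the inequality reads
$$\int\!\!\int_0^{u}\phi'(\xi)\operatorname{div}_z(\mathbf a\psi)\,d\xi\,dz+\int\Big(b\phi'+\frac{\sigma^2}2\phi''\Big)\psi\,d\nu+\iint\sigma\phi'(u)\psi\,dx\,dB\ \ge0.$$

By the standard passage from entropy inequalities to the kinetic formulation [LPT, DV1], the left side equals $\int\phi''\psi\,dm$ for a measure $m\ge0$. This is (K) with $q=m-\frac12\sigma^2\nu$.

The bound on $\|u\|_\infty$ in [CZ] is exponential in a norm of a Gaussian process, so it has all moments by Fernique's theorem. Taking $\phi=\xi^2$ then shows that $\mathbb Em$ is locally finite. Theorem C applies, and almost surely $u=u_R$ for some integer $R$. ∎

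## 4. Uniform bounds on the torus

We use the following facts from [DV1, DV2]; for the viscous equation see also [GR]. They hold for every $C^2$ flux whose derivatives have polynomial growth.

**(F1)** For each datum in $L^1_0$, equation (1) has a unique kinetic solution, with continuous paths in $L^1_0$. Solutions driven by the same noise are jointly Markov, and $\|u(t)-v(t)\|_1$ is almost surely nonincreasing.

**(F2)** The periodic extension of $u$ solves (K) with $b=0$ and $q=m-\frac12G^2\nu$, where $m\ge0$. For bounded data, $X_p(t)=\mathbb E\int\langle u(t)\rangle^p\,dx$ is locally bounded. With $\Theta=\langle\cdot\rangle^p$ and $p\ge2$,
$$X_p(t_1)+\mathbb E\int_{t_0<t<t_1}\Theta''\,dm\le X_p(t_0)+\tfrac12\,\mathbb E\int_{t_0<t<t_1}G^2\Theta''\,d\nu.$$

**(F3)** For smooth data, the equation with an added term $\eta\Delta u\,dt$ has a unique solution $u^\eta$. This remains true if a bounded, adapted, Lipschitz drift with values in a finite-dimensional space of smooth functions is added. Without that drift, $u^\eta(t)\to u(t)$ in $L^2(\Omega\times\mathbb T^d)$ as $\eta\to0$, locally uniformly in $t$.

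Since $\Theta''\asymp\langle\xi\rangle^{p-2}$, (F2) and Gronwall's lemma give, for $t_0\le t_1\le t_0+3$,
$$X_p(t_1)+\mathbb E\int_{t_0<t<t_1}\langle\xi\rangle^{p-2}\,d\mathfrak d\le C_pX_p(t_0).\tag{14}$$
By (F1) and Fatou's lemma, it suffices to prove parts 1 and 2 of Theorem A for bounded data.

For an interval $I$ and a function $y$ on $\mathbb T^d$, define
$$\omega(I)=\inf_{|n|=1}\operatorname{osc}_I(n\cdot a),\qquad \pi_I(y,h)=\big|\{x:y(x)\le\min I,\ y(x+h)\ge\max I\}\big|,$$
$$\Pi_I(y)=\int_{[0,1]^d}\pi_I(y,h)\,dh=|\{y\le\min I\}|\;|\{y\ge\max I\}|.$$

**Lemma 4.** *There is $C_2=C_2(d,K)$ such that, if $\tau:=C_2|h|/\omega(I)<t_1<t_2$, then*
$$\mathbb E\int_{t_1}^{t_2}\pi_I(u(t),h)\,dt\le\frac{C|h|}{\omega(I)|I|^2}\ \mathbb E\,\mathfrak d\big((t_1-\tau,t_2+\tau)\times\mathbb T^d\times I\big).$$

*Proof.* For $e=(e_0,n)$, Lemma 1 gives $|He|\ge c\,\omega(I)|n|$. By duality,
$$|H^{-1}(0,h)|\le s:=C|h|/\omega(I).$$
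So $z$ and $z+(0,h)$ both lie in $Q(z_*)$ whenever $z_*\in z+(0,h/2)+\frac s2HB_1$. This set of $z_*$ has measure $2^{-d-1}|Q|$.

For fixed $z_*$, consider the $z$ such that $z$ and $z+(0,h)$ lie in $Q(z_*)$, $u(z)\le\min I$ and $u(z+(0,h))\ge\max I$. Their measure is at most the minimum in (8). Condition (7) holds trivially.

Integrate (8) over $z_*\in(t_1-s,t_2+s)\times[0,1]^d$, use periodicity, and divide by $|Q|$. The claim follows with $\tau=(1+C_0)s$. ∎

**Lemma 5.** *Let $y\in L_0^1$, $p\ge1$, $R>0$ and $R_j=2^jR$. Then*
$$\|y\|_p^p\le C_p\,\mathcal P,\qquad\text{where}\quad\mathcal P=R^p+\sum_{j\ge0,\ \pm}R_j^p\,\Pi_{\pm[R_j,2R_j]}(y).$$

*Proof.* By symmetry, assume that $y$ has a median $\bar y\ge0$. Then $|\{y\ge-R_j\}|\ge\frac12$, so
$$\int y_-^p\le(2R)^p+\sum_j(4R_j)^p\,|\{y\le-2R_j\}|\le C\mathcal P.$$
Since $\bar y\le2\int y_+=2\int y_-$, we also get $\bar y^p\le C\mathcal P$. Finally, $|\{y\le R_j\}|\ge\frac12$ whenever $R_j\ge\bar y$. Hence
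$$\int y_+^p\le C(R+\bar y)^p+\sum_{R_j\ge\bar y}(4R_j)^p\,|\{y\ge2R_j\}|\le C\mathcal P.\qquad∎$$

**Proof of Theorem A, part 1.** We first show that $\omega(\pm[R,2R])\ge cR$ for $R\ge1$. Let $|n|=1$ and $\phi=n\cdot(a-a(R))$. Lemma 1, (A1) and (A2) give
$$\operatorname{osc}_{[R,2R]}\phi\ge\sup_{[R,2R]}|\phi|\ge c\sup_{[-2R,2R]}|\phi|\ge cR\sup_{[0,1]}|\phi'|\ge cR.$$
The negative interval is treated in the same way.

Fix $t_0\ge0$ and $0<t\le1$. Let $R=R_*/t$, with $R_*$ large. For the intervals $\pm[R_j,2R_j]$ and for $h\in[0,1]^d$, the time $\tau$ in Lemma 4 is at most $C/R<t/4$. The prefactor in Lemma 4 is at most $CR_j^{-3}$. Also $R_j^{p-3}\le R^{-1}\langle\xi\rangle^{p-2}$ on these intervals.

Lemmas 4 and 5 therefore give
$$\int_{t_0+t/2}^{t_0+3t/4}X_p\le CtR^p+\frac CR\,\mathbb E\int_{(t_0+t/4,\;t_0+t)\times\mathbb T^d\times\mathbb R}\langle\xi\rangle^{p-2}\,d\mathfrak d.$$
Applying (14) on both sides,
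$$X_p(t_0+t)\le CR_*^pt^{-p}+CR_*^{-1}X_p(t_0+t/4).$$
The finite quantity $Y=\sup_{0<t\le1}t^pX_p(t_0+t)$ thus satisfies $Y\le CR_*^p+4^pCR_*^{-1}Y$. For $R_*$ large this gives $Y\le C_p$. The bound is independent of $t_0$ and of the datum, which proves part 1. ∎

**Proof of Theorem A, part 2.** By part 1 we may assume $|h|\le1$. Fix $0<\delta\le1$, and let $I_j=[j\delta,(j+1)\delta]$. Let $S_j\subset[t,t+1]\times\mathbb T^d$ be the set where $I_j$ lies between $u$ and $u(\cdot+h)$. We claim that
$$\sum_j\langle j\delta\rangle^p\,\mathbb E|S_j|\le C_p|h|\,\delta^{-\ell-2}.\tag{15}$$

By (A2), $\tau_j:=C_2|h|/\omega(I_j)\le C|h|\delta^{-\ell}\langle j\delta\rangle^r$. For the indices with $\tau_j\le1$, apply Lemma 4 with $\pm h$. Their total contribution is at most
$$C|h|\delta^{-\ell-2}\ \mathbb E\int_{(t-1,t+2)\times\mathbb T^d\times\mathbb R}\langle\xi\rangle^{p+r}\,d\mathfrak d.$$
The last expectation is bounded, by (14) and part 1.

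For the other indices, insert the factor $\tau_j>1$ and use
$$\sum_j\langle j\delta\rangle^{p+r}\mathbf 1_{S_j}\le C\delta^{-1}\big(\langle u\rangle+\langle u(\cdot+h)\rangle\big)^{p+r+1}.$$
Together with part 1, this proves (15).

By (15), the expected measure of $\{|D_hu|>2\delta\}$ is at most $\min(1,C|h|\delta^{-\ell-2})$. With $\delta=1$ we also have the pointwise bound
$$|D_hu|^p\mathbf 1_{|D_hu|>2}\le C\sum_j\langle j\rangle^p\mathbf 1_{S_j}.$$
Consequently
$$\mathbb E\int_t^{t+1}\|D_hu\|_p^p\le C|h|+C\int_0^1\delta^{p-1}\min(1,|h|\delta^{-\ell-2})\,d\delta,$$
which gives part 2. ∎

## 5. Synchronization and the invariant measure

We use the $L^1$ estimate for linear parabolic equations. If $\partial_tw+\operatorname{div}(Vw)=\eta\Delta w+S$ with $V$ bounded, then for every $\lambda\ge0$
$$\|w(T)\|_1\le e^{-\lambda(T-t_0)}\|w(t_0)\|_1+\int_{t_0}^Te^{-\lambda(T-t)}\|S+\lambda w\|_1\,dt.\tag{16}$$
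This is the usual estimate, applied to $e^{\lambda t}w$.

**Proof of Theorem A, part 3.** Let $0<\varepsilon<\frac12$. The exponents $C$ below do not depend on $\varepsilon$ or on the data of $u$ and $v$. Let $y_0$ be smooth and of mean zero, with $\|y_0\|_{C^1}\le\varepsilon^{-C_3}$. The exponent $C_3$ is fixed in Step 4.

**Step 1: decay without noise.** Let $y$ solve (1) with $W=0$ and datum $y_0$. Then $|y|\le\varepsilon^{-C_3}$, the total dissipation is at most $\varepsilon^{-2C_3}$, and $\|y(t)\|_1$ is nonincreasing.

Apply Lemma 4 and (A2) to the intervals $I_j=[j\varepsilon,(j+1)\varepsilon]$ contained in $[-\varepsilon^{-C_3},\varepsilon^{-C_3}]$. This gives
$$\int_{\varepsilon^{-C}}^\infty\sum_j\Pi_{I_j}(y(t))\,dt\le\varepsilon^{-C}.$$
We also have
$$\|y\|_1\le\iint|y(x)-y(x')|\,dx\,dx'\le2\varepsilon+2\varepsilon\sum_j\Pi_{I_j}(y).$$
Hence $\|y(T)\|_1\le3\varepsilon$ at a time $T=\varepsilon^{-C}$ that does not depend on $y_0$.

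**Step 2: small noise.** Let $u^\eta$ and $y^\eta$ be the forced and unforced viscous solutions with datum $y_0$. The function $w=u^\eta-W-y^\eta$ satisfies the equation preceding (16), with $Vw=A(u^\eta)-A(y^\eta+W)$ and
$$S=\eta\Delta W-\big(a(y^\eta+W)-a(y^\eta)\big)\cdot\nabla y^\eta-a(y^\eta+W)\cdot\nabla W.$$
We have $\|y^\eta\|_\infty+\|\nabla y^\eta\|_1\le C\|y_0\|_{C^1}$.

For $\varrho\le1$, consider the event
$$\Omega_\varrho=\Big\{\sup_{[0,T]}\|W\|_{C^1}\le\varrho\Big\}.$$
On it, $\|S\|_1\le\eta\|\Delta W\|_1+\varepsilon^{-C}\varrho$. Use (16) with $\lambda=0$, and let $\eta\to0$. If $\varrho=\varepsilon^{C}$ with $C$ large, we conclude that on $\Omega_\varrho$ the forced solution started from $y_0$ has $L^1$ norm at most $4\varepsilon$ at time $T$.

**Step 3: the probability of small noise.** We use a standard covering argument (cf. [KL]). With probability at least $\frac12$, $W|_{[0,1]}$ lies in a fixed ball of $C^{1/3}([0,1];C^2)$. For $\varrho'\le\frac12$, this ball can be covered by $\exp(\varrho'^{-C})$ balls of radius $\varrho'$ in $C([0,1];C^1)$.

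By Anderson's inequality, the centred ball has the largest Gaussian measure among balls of a given radius. Brownian scaling with $\varrho'=\varrho/\sqrt T$ then gives
$$\mathbb P(\Omega_\varrho)\ge\exp(-\varepsilon^{-C}).$$

**Step 4: iteration.** Mollify $u$ and $v$ in space at scale $\varepsilon^{\ell+2}$. Use part 1, part 2 with $p=1$, and Markov's inequality. They give a deterministic time $t_*\in[2,3]$ with the following property. With probability at least $\frac12$, both $u(t_*)$ and $v(t_*)$ are within $C\varepsilon$ in $L^1$ of smooth mean-zero functions whose $C^1$ norms are at most $\varepsilon^{-C_3}$.

Apply Steps 2 and 3 to the noise after time $t_*$, and use (F1). For all data we obtain
$$\mathbb P\big(\|u(T+3)-v(T+3)\|_1\le C_4\varepsilon\big)\ge\exp(-\varepsilon^{-C_5}).$$
We may assume $T+3\le\varepsilon^{-C_5}$. The distance between $u$ and $v$ is nonincreasing, so the Markov property gives
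$$\mathbb P\big(\|u(t)-v(t)\|_1>C_4\varepsilon\big)\le\big(1-\exp(-\varepsilon^{-C_5})\big)^{\lfloor t\varepsilon^{C_5}\rfloor}.$$

For large $t$, choose $\varepsilon$ so that $\varepsilon^{-C_5}=\frac12\log t$. The right side is then at most $C/t$. The Cauchy–Schwarz inequality and part 1 give the rate in part 3. Almost sure convergence follows from the monotonicity of the distance. ∎

**Proof of Theorem A, part 4.** Extend $W$ to negative times, and let $u^s$ be the solution started from $0$ at time $s$. By part 3 and the Markov property, for $s'<s\le t-2$,
$$\mathbb E\|u^{s}(t)-u^{s'}(t)\|_1\le C(\log(t-s))^{-c}.$$
So $u^s(t)$ converges in $L^1(\Omega;L^1_0)$ as $s\to-\infty$. The limit $\bar u(t)$ is a function of the past increments of $W$. It is stationary by shift invariance, and it is a solution by (F1).

Its law $\mu$ is therefore invariant. Part 3 with $v=\bar u$ gives the bound on $\mathcal W_1$. Since the law of every solution converges to $\mu$, there is no other invariant measure. ∎

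## 6. Polynomial mixing

**Proof of Theorem B.** Let $u_0,v_0$ be smooth and of mean zero. Fix a small $\varepsilon>0$. For large $T$ put
$$\lambda=\frac{\log T}T,\qquad N=T^{\gamma_0(\ell+2)},\qquad R=T^\varepsilon.$$

Let $\zeta\ge0$ be a Schwartz function of integral one whose Fourier transform is supported in the unit ball. Let $\mathcal S$ be convolution with $N^d\zeta(N\cdot)$. Let $\mathcal T$ be the radial retraction of $L^2$ onto its ball of radius $2R$. Define
$$\mathcal R(y)=\|y-\mathcal Sy\|_1+(\|y\|_2-R)_+.$$
The functional $\mathcal R$ is Lipschitz on $L^2$, and $\mathcal R(y)\le3\|y\|_2$.

**Step 1: a weak feedback.** Let $u^\eta,v^\eta$ be the viscous solutions with data $u_0,v_0$. Let $\tilde v$ solve the viscous equation with datum $v_0$ and the extra drift
$$\Xi=\lambda\,\mathbf 1_{t\ge2}\,\mathcal T\mathcal S(u^\eta-\tilde v).$$
The difference $w=u^\eta-\tilde v$ satisfies (16) with $S=-\Xi$. Moreover,
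$$\|w-\mathcal T\mathcal Sw\|_1\le\|w-\mathcal Sw\|_1+(\|\mathcal Sw\|_2-2R)_+\le\mathcal R(u^\eta)+\mathcal R(\tilde v).$$
Hence
$$\|w(T)\|_1\le e^{-\lambda(T-2)}\|u^\eta(2)-v^\eta(2)\|_1+\lambda\int_2^Te^{-\lambda(T-t)}\big(\mathcal R(u^\eta)+\mathcal R(\tilde v)\big)dt.\tag{17}$$

**Step 2: the cost of the feedback.** The drift $\Xi$ has mean zero, contains only frequencies $|n|\le N$, and satisfies $\|\Xi\|_2\le2\lambda R$. So $\Xi=\sum_n\sigma_ne_nh_n$, where
$$\int_0^T\sum_nh_n^2\,dt\le\vartheta^2,\qquad\vartheta:=C\lambda RN^\varkappa\sqrt T=CT^{\varepsilon-\gamma_0}\log T.$$
The last equality uses $\gamma_0(1+\varkappa(\ell+2))=\frac12$. For large $T$ we have $\vartheta\le1$.

By Girsanov's theorem and uniqueness, there is a probability measure $\mathbb Q$ under which $\tilde v$ has the law that $v^\eta$ has under $\mathbb P$. The density $Z=d\mathbb P/d\mathbb Q$ is the terminal value of a $\mathbb Q$-exponential martingale, so
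$$\mathbb E_{\mathbb Q}(Z-1)^2\le e^{\vartheta^2}-1\le2\vartheta^2.$$
Thus for every measurable $\psi$ with $|\psi(y)|\le3\|y\|_2$, and every $t\le T$,
$$|\mathbb E\psi(\tilde v(t))-\mathbb E\psi(v^\eta(t))|\le C\vartheta\,\big(\mathbb E\|v^\eta(t)\|_2^2\big)^{1/2}.\tag{18}$$

**Step 3: conclusion.** Let $\psi$ be $1$-Lipschitz on $L_0^1$, with $\psi(0)=0$. Combine (17) with (18), applied both to $\psi$ and to $\mathcal R$. The resulting inequality involves only $u^\eta$ and $v^\eta$, so by (F3) we may let $\eta\to0$. With Theorem A, part 1, we obtain
$$|\mathbb E\psi(u(T))-\mathbb E\psi(v(T))|\le C\vartheta+\frac CT+\lambda\int_2^Te^{-\lambda(T-t)}\,\mathbb E\big[\mathcal R(u)+\mathcal R(v)\big]dt.$$

By Theorem A, parts 1 and 2, for $t\ge2$ and $p$ large,
$$\int_t^{t+1}\mathbb E\,\mathcal R(u)\le CN^{-1/(\ell+2)}+C_pR^{1-p}\le CT^{-\gamma_0}.$$
The same bound holds for $v$. Therefore
$$|\mathbb E\psi(u(T))-\mathbb E\psi(v(T))|\le C_\varepsilon T^{\varepsilon-\gamma_0}\log T.$$

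By (F1) this extends to all data in $L^1_0$. Integrate in $v_0$ against $\mu$ and apply Kantorovich duality. Since $\varepsilon$ is arbitrary, this proves the theorem for large times. Bounded times $t\ge1$ are covered by Theorem A, part 1. ∎

## 7. Three examples

**Sharpness of Theorem A, part 2.** Take the multidimensional Burgers flux and put $\alpha=1/(d+2)$. Let $\bar u(t,x_d)$ be the stationary solution of the one-dimensional equation with flux $u^{d+1}/(d+1)$ and noise $\sin(2\pi x_d)\,d\beta$. It is not constant in $x_d$, since $0$ is not a solution.

For $N\in\mathbb N$, the function $u_N=N^{-\alpha}\bar u(N^{2\alpha}t,Nx_d)$ is a stationary solution of (1) with noise $\sin(2\pi Nx_d)\,d\tilde\beta$, where $\tilde\beta$ is a Brownian motion. Here $\sup G=1$ for every $N$. For a suitable fixed $h_0$,
$$\mathbb E\|D_{h_0/N}u_N\|_p^p=c\,N^{-p/(d+2)},\qquad c>0.$$
So for $p<d+2$ the exponent cannot be improved with a constant that depends on the noise only through $\sup G$.

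**Sharpness of Theorem C** (cf. [DW]). Let $a=a(\xi)$ have exact type $\ell$. Then $n\cdot(a(\xi)-a(\xi_0))=O(|\xi-\xi_0|^\ell)$ for some $\xi_0$ and some $n\neq0$. Choose $\tau$ so that $\int_{\xi_0}^{\xi_0+\delta}(\tau+n\cdot a)=0$.

Let $u$ alternate between $\xi_0$ and $\xi_0+\delta$ across the planes $\tau t+n\cdot x\in\delta^{\ell+2}\mathbb Z$. Then $u$ solves (K) with $b=g_k=0$. Each plane contributes $O(\delta^{\ell+2})$ per unit area to $|q|$, so $|q|$ is locally bounded uniformly in $\delta$. The local $W^{\alpha,1}$ seminorm of $u$ is of order $\delta^{1-\alpha(\ell+2)}$, which is unbounded if $\alpha>1/(\ell+2)$.

**Failure of uniqueness on the sphere.** On $S^2$, take $F_u(x,\xi)=e(\xi)\times x$ with $e(\xi)=(\xi,\xi^2,\xi^3)$. This flux is polynomial, divergence free and of type $3$.

Let $\lambda$ be large. For $\xi\in[1,1+\frac1{2\lambda}]$, let $\mathcal C_\xi$ be the cap with centre $e(\xi)/|e(\xi)|$ and radius $1-\lambda(\xi-1)$. The radius decreases faster than the centre moves, so the caps are nested. They are therefore the superlevel sets of a nonconstant Lipschitz function $u$.

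Each $\mathcal C_\xi$ is invariant under the rotation field $F_u(\cdot,\xi)$, so $u$ is a steady entropy solution of the unforced equation. The constant with the same mean is another one. Hence the analogue of Theorem A, part 4, fails on $S^2$ for $W=0$.
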